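\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Lim}{Lim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Coarse embeddability does not imply uniform embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a separable reflexive Banach space that contains a bi-Lipschitz copy of a net of $\ell_2$, but into which $\ell_2$ does not embed uniformly. If reflexivity is not required, then $\ell_2$ can be replaced by any infinite dimensional space with an unconditional basis. We also show that every net of every infinite dimensional Banach space carries a Lipschitz function from which all uniformly continuous functions diverge at a linear rate.
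\end{abstract}

\maketitle

\section{Introduction}

For a mapping $F:X\to Y$ between real Banach spaces and $t>0$, write
$$
\omega_F(t)=\sup_{\|x-x'\|\le t}\|F(x)-F(x')\|\qquad\text{and}\qquad \rho_F(t)=\inf_{\|x-x'\|\ge t}\|F(x)-F(x')\|.
$$
One calls $F$ a uniform embedding if $\lim_{t\to0}\omega_F(t)=0$ and $\rho_F>0$, and a coarse embedding if $\omega_F<\infty$ and $\lim_{t\to\infty}\rho_F(t)=\infty$. A $1$-net of $X$ is a $1$-separated set $\mathscr N\subseteq X$ such that the closed unit balls centered at $\mathscr N$ cover $X$. A bi-Lipschitz embedding of $\mathscr N$ into $Y$ gives a coarse embedding of $X$ into $Y$. See~\cite{BL00} for background.

Kalton asked (see~\cite{Ros17}) whether $X$ embeds coarsely into $Y$ if and only if it embeds uniformly into $Y$. This is true when $Y$ is a Hilbert space~\cite{AMM85,Ran06} or $Y=\ell_\infty$~\cite{Kal11}, whereas the corresponding statement for equivalences is false~\cite{Kal12}. Rosendal~\cite{Ros23} proved that uniform embeddability implies coarse embeddability if $Y$ contains $Y\oplus Y$ isomorphically. In the other direction, coarse embeddings can be made continuous~\cite{Bra17}, and the difficulty is uniform continuity. Answering a question of Rosendal, Naor~\cite{Nao15} found spaces $X,Y$ and a Lipschitz function $f$ from a $1$-net of $X$ to $Y$ that is not within bounded distance of any uniformly continuous $F:X\to Y$. This rules out one way of producing uniform embeddings, but not their existence, and both implications in Kalton's question are recorded as open in the recent paper~\cite{Das26}.

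We strengthen Naor's theorem to a negative answer to Kalton's question. Our function $f$ is bi-Lipschitz, and every uniformly continuous $F$, whether related to $f$ or not, collapses distances.

\begin{theorem}\label{thm:main}
Let $X$ be an infinite dimensional Banach space with an unconditional basis, and let $\mathscr N$ be a $1$-net of $X$. There exist a separable Banach space $Y$, a bi-Lipschitz embedding $f:\mathscr N\to Y$ and $c>0$ such that every uniformly continuous $F:X\to Y$ satisfies
\begin{equation}\label{eq:collapse}
\forall\,R>0,\qquad \inf\big\{\|F(x)-F(x')\|_Y:\ x,x'\in RB_X,\ \|x-x'\|_X\ge cR\big\}=0.
\end{equation}
Thus $X$ embeds coarsely but not uniformly into $Y$. If $X$ has finite cotype, for example if $X=\ell_2$, then $Y$ can be taken to be reflexive.
\end{theorem}

In the Hilbertian case we obtain more, namely the following strengthening of the example in~\cite{Kal12}.

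\begin{theorem}\label{thm:equiv}
There is a separable reflexive Banach space $Y$ into which $\ell_2$ does not embed uniformly, yet there are a bijection $\Psi:\ell_2\oplus Y\to Y$ and $C\ge1$ such that
$$
\forall\,u,u'\in\ell_2\oplus Y,\qquad C^{-1}\|u-u'\|-C\le\|\Psi(u)-\Psi(u')\|\le C\|u-u'\|+C.
$$
\end{theorem}

By moving the points in~\eqref{eq:collapse} to the net, one sees that in Theorem~\ref{thm:main} every uniformly continuous $F:X\to Y$ satisfies
\begin{equation}\label{eq:linear}
\liminf_{R\to\infty}\frac1R\sup_{x\in\mathscr N\cap RB_X}\|F(x)-f(x)\|_Y>0.
\end{equation}
This is the fastest possible divergence, since $F$ and $f$ grow at most linearly. If $f$ is only required to be Lipschitz, as in~\cite{Nao15}, then this conclusion holds for all infinite dimensional domains, with a single target.

\begin{theorem}\label{thm:all}
There is a separable reflexive Banach space $Y$ with the following property. For every infinite dimensional Banach space $X$ and every $1$-net $\mathscr N$ of $X$ there is a Lipschitz function $f:\mathscr N\to Y$ such that~\eqref{eq:linear} holds for every uniformly continuous $F:X\to Y$.
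\end{theorem}

When $\dim X<\infty$ a Lipschitz extension always exists~\cite{JLS86}, so Theorem~\ref{thm:all} determines the spaces that can serve as the domain in Naor's theorem. Also, $Y$ cannot be superreflexive in any of these theorems. Indeed, $f$ has a Lipschitz extension with values in a space $\ell_\infty(\Gamma)\supseteq Y$, its range stays within bounded distance of $Y$, and for superreflexive $Y$ such a neighborhood admits a uniformly continuous retraction onto $Y$ (see~\cite{Lin64} and~\cite[Chapter~1]{BL00}).

We leave two questions open. We do not know if the first assertion of Theorem~\ref{thm:main} holds for every separable infinite dimensional $X$. We also do not settle the other implication in Kalton's question, i.e., whether uniform embeddability always implies coarse embeddability.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The targets are sums of renormings of one space, in the spirit of Kalton's constructions~\cite{Kal04,Kal12}. We use the concentration phenomena of Kalton~\cite{Kal07} and of Baudier, Lancien and Schlumprecht~\cite{BLS18}. Since these obstruct coarse embeddings as well, they cannot be applied to $Y$ itself. We apply them first to the sequence of norms of the coordinates of $F$. Uniform continuity then allows us to pass to a much finer scale and treat the finitely many coordinates that remain. The reflexive target also uses the interpolation scheme of~\cite{DFJP74}, with the $\ell_2$ sum replaced by another sum as in~\cite{AF00}.

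\subsection{Preliminaries}
After passing to a larger equivalent norm, $X$ has a normalized $1$-unconditional basis $(e_i)$. Uniformly continuous mappings are bounded on balls. By rescaling and composing with a radial retraction, \eqref{eq:collapse} therefore reduces to finding $c>0$ such that
\begin{equation}\label{eq:goal}
\inf\big\{\|F(x)-F(x')\|_Y:\ x,x'\in 2B_X,\ \|x-x'\|\ge c\big\}=0
\end{equation}
for every uniformly continuous $F:X\to Y$ with $\sup_x\|F(x)\|_Y<1$.

The embedding $f$ will come from the following lemma. Throughout, $\gamma_s=2^{-s^2}$ for $s\in\N$.

\begin{lemma}\label{lem:embed}
Let $\pi$ be a seminorm on a normed space $M$. Suppose that $\sigma:B_X\to2B_M$ satisfies $\sigma(0)=0$ and $\pi(\sigma(x)-\sigma(x'))=\|x-x'\|$ for all $x,x'\in B_X$. Let $\|\cdot\|_Y$ be a seminorm on the finitely supported $M$-valued sequences such that
\begin{equation}\label{eq:sandwich}
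\max_s\pi(v_s)\le\|v\|_Y\le\sum_s\big(\pi(v_s)+\gamma_s\|v_s\|\big).
\end{equation}
Then some mapping of $\mathscr N$ into these sequences is bi-Lipschitz with respect to $\|\cdot\|_Y$.
\end{lemma}

\begin{proof}
Take a Lipschitz $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[\frac18,\frac12]$ and vanishes outside $[\frac1{16},1]$. Then $\phi(x)=\chi(\|x\|)x$ is a Lipschitz mapping from $X$ to $B_X$. Put $f(x)_s=2^s\sigma(\phi(2^{-s}x))$. At most five of these entries are nonzero, so
$$
\|f(x)-f(x')\|_Y\le10\,\mathrm{Lip}(\phi)\|x-x'\|+4\sum_s2^s\gamma_s,
$$
and $f$ is Lipschitz on $\mathscr N$. Let $x,x'\in\mathscr N$ be distinct, with $\|x\|\ge\|x'\|$. Then $\|x\|\ge\frac12$, so $2^{-s}\|x\|\in[\frac14,\frac12]$ for some $s\in\N$. If $\|x'\|\ge\|x\|/2$, then $\pi(f(x)_s-f(x')_s)=\|x-x'\|$. Otherwise $\pi(f(x)_s-f(x')_s)\ge\|x\|-\|x'\|\ge\|x-x'\|/3$.
\end{proof}

Fix a nonprincipal ultrafilter $\mathscr U$ on $\N$. For $\bn=(n_1,\ldots,n_k)$, let $\lim_\bn$ stand for $\lim_{n_1\to\mathscr U}\cdots\lim_{n_k\to\mathscr U}$. This is the limit along an ultrafilter on $\N^k$, to which the words ``almost every'' refer. If $h$ maps $\N^k$ into a compact Hausdorff space, put $h_j=\lim_{n_{j+1}\to\mathscr U}\cdots\lim_{n_k\to\mathscr U}h$. Thus $h_j$ depends only on $n_1,\ldots,n_j$, $h_k=h$, and $h_0$ is constant. A vector valued $h$ \emph{has steps at most $\kappa$} if $\|h(\bn)-h(\bn')\|\le\kappa$ whenever $\bn$ and $\bn'$ differ in one entry. When the limits are weak or weak$^*$ limits and the (semi)norm is lower semicontinuous for that topology, this implies that $\|h_j-h_{j-1}\|\le\kappa$.

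If $(e_i)$ is boundedly complete, put $u_n=e_n$. Otherwise let $(u_n)$ be a normalized block basis equivalent to the usual basis of $c_0$; see~\cite[Section~1.c]{LT77}. Let $\lambda_k=\lim_\bn\|u_{n_1}+\dots+u_{n_k}\|$, so that $1=\lambda_1\le\lambda_2\le\cdots$. For a real sequence $t$ supported in $\{1,\ldots,m\}$, define
$$
x_t=x_t(\bk,\bn)=\sum_{j=1}^m\frac{t_j}{\lambda_{k_j}}\sum_{i=1}^{k_j}u_{n_{j,i}}.
$$
Here $\bk\in\N^m$ and the entries of $\bn=(n_{j,i})$ are ordered lexicographically. Write $\Lim=\lim_\bk\lim_\bn$. Inserting variables on which a function does not depend has no effect on these limits. The entries of almost every $\bn$ are strictly increasing, so $\tn{t}=\Lim\|x_t\|$ is a $1$-unconditional norm, and
$$
\|t\|_\infty\le\tn t\le\Lambda_m\|t\|_\infty,\qquad\text{where}\qquad\Lambda_m=\tn{\mathbf 1_{\{1,\ldots,m\}}}.
$$
We distinguish two cases, according to whether the nondecreasing sequence $(\Lambda_m)$ is bounded. If $X$ has cotype $q<\infty$, then $\Lambda_m$ is at least a constant multiple of $m^{1/q}$, so we are in the unbounded case. In that case $Y$ will be reflexive.

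\subsection{The bounded case}\label{sec:bounded}
Suppose that $\Lambda=\sup_m\Lambda_m<\infty$. Let $Q:\ell_1\to X$ be a metric quotient map and let $\sigma:B_X\to2B_{\ell_1}$ be a right inverse of $Q$ with $\sigma(0)=0$. Let $Y_s$ be $\ell_1$ with the norm $\|Qv\|+\gamma_s\|v\|_1$, and put $Y=(\bigoplus_sY_s)_1$. Lemma~\ref{lem:embed} supplies $f$, and it remains to prove~\eqref{eq:goal}.

For a nonempty finite set $A\subseteq\N$ of even size, define
$$
t_A(j)=\frac{2}{\Lambda|A|}\min\big\{|A\cap[1,j)|,\,|A\cap[j,\infty)|\big\},\qquad x_A=x_{t_A}.
$$
Then $t_A$ is supported in $(\min A,\max A]$ and $1/\Lambda\le\tn{t_A}\le1$. If $|A|=2d$, then $\tn{t_A-t_B}\le1/d$ in each of the following situations:
\begin{itemize}
\item $|B|=2d$ and the sets interlace, i.e., their elements satisfy $a_1\le b_1\le a_2\le\dots\le a_{2d}\le b_{2d}$;
\item $|B|=2dr$ and $A$ consists of every $r$th element of $B$.
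\end{itemize}

We use the following theorem of Kalton~\cite[Section~4]{Kal07}. Let $g$ map the $k$-element subsets of an infinite set $I\subseteq\N$ into a reflexive space, with $\|g(A)-g(B)\|\le\kappa$ whenever $A$ and $B$ interlace. Then for every $\kappa'>2\kappa$ there is an infinite $I'\subseteq I$ such that $\|g(A)-g(B)\|\le\kappa'$ for all $k$-element sets $A,B\subseteq I'$.

\begin{lemma}\label{lem:bumps}
Let $G:X\to\ell_1$ be bounded and uniformly continuous, let $I\subseteq\N$ be infinite and let $\eta>0$. There are an infinite $J\subseteq I$, $d\in\N$ and $z\in\ell_1$ such that $\Lim\|G(x_B)-z\|\le\eta$ for every $B\subseteq J$ with $|B|\in2d\N$.
\end{lemma}

\begin{proof}
The Mazur map is a uniform homeomorphism between balls of $\ell_1$ and $\ell_2$, so we may replace $\ell_1$ by $\ell_2$. The form $\Lim\langle\cdot,\cdot\rangle$ is a semi-inner product on the bounded $\ell_2$-valued functions of the variables $(k_j,n_{j,i})$ that involve finitely many $j$. Let $g(A)$ be the class of $G(x_A)$ in the associated Hilbert space. Choose $d$ with $3\omega_G(2/d)<\eta$. In both situations above, $\|g(A)-g(B)\|\le\omega_G(2/d)$. Kalton's theorem and the triangle inequality therefore give an infinite $I'\subseteq I$ such that
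$$
\Lim\|G(x_A)-G(x_B)\|_2\le\eta\qquad\text{whenever }A,B\subseteq I',\ |A|=2d,\ |B|\in2d\N.
$$
Let $A$ consist of the first $2d$ elements of $I'$, let $J=I'\smallsetminus A$, and let $z=\Lim G(x_A)$ in the weak topology. If $B\subseteq J$, then $x_A$ and $x_B$ depend on separate groups of variables $(\bk',\bn')$ and $(\bk'',\bn'')$, and $\Lim=\lim_{\bk'}\lim_{\bk''}\lim_{\bn'}\lim_{\bn''}$. The functions
$$
w\mapsto\lim_{\bn''}\|w-G(x_B)\|_2\qquad\text{and}\qquad w\mapsto\lim_{\bk''}\lim_{\bn''}\|w-G(x_B)\|_2
$$
are convex and continuous, hence weakly lower semicontinuous. Passing to the weak limit of $G(x_A)$, first in $\bn'$ and then in $\bk'$, gives $\Lim\|z-G(x_B)\|_2\le\eta$.
\end{proof}

Let $F=(F_s):X\to Y$ be bounded and uniformly continuous. Apply Lemma~\ref{lem:bumps} to $G(x)=(\|F_s(x)\|_{Y_s})_s$, and choose $s_0$ with $\sum_{s>s_0}|z_s|\le\eta$. Then
$$
\Lim\sum_{s>s_0}\|F_s(x_B)\|_{Y_s}\le2\eta\qquad\text{whenever }B\subseteq J,\ |B|\in2d\N.
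$$
Since $Y_1\oplus\dots\oplus Y_{s_0}$ is isomorphic to $\ell_1$, the lemma also holds for this space with its own norm. Apply it to $(F_s)_{s\le s_0}$ and $J$, obtaining $J'\subseteq J$ and $d'$. Take $B,B'\subseteq J'$ of size $2dd'$ with $\max B<\min B'$. Then $\Lim\|F(x_B)-F(x_{B'})\|_Y\le6\eta$, while $\tn{t_B},\tn{t_{B'}}\le1$ and $\tn{t_B-t_{B'}}\ge1/\Lambda$. This proves~\eqref{eq:goal} with $c=1/(2\Lambda)$.

\subsection{A seminorm on measures}
Assume from now on that $\Lambda_m\to\infty$. Since $\Lambda_m\le\sup_k\lambda_k$, we have $\lambda_k\to\infty$. Hence $(e_i)$ is boundedly complete, and $K=B_X$ is compact and metrizable under coordinatewise convergence. Let $M=C(K)^*$, with the total variation norm. We shall construct a seminorm on $M$ that dominates the metric of $K$, and for which functions into $B_M$ with small steps are concentrated.

Let $\mathcal A$ be the Banach algebra of formal power series $a=\sum_wa_ww$ in commuting variables $(\xi_{i,q})_{i,q\in\N}$ with $\|a\|=\sum_w|a_w|<\infty$, where $w$ ranges over the monomials. Enumerate the monomials, and let $P_m$ be the projection onto the first $m$ of them. Topological terms in $\mathcal A$ refer to coefficientwise convergence. Bounded closed sets are compact and metrizable, and multiplication is continuous because a monomial has finitely many factorizations.

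Put $\tau(t)=\max\{-1,\min\{1,t\}\}$. For $x=\sum_ix_ie_i\in K$, let $a(x)$ be the result of substituting $\xi_{i,q}=\tau(qx_i)$ in $a$. This is a contractive homomorphism from $\mathcal A$ to $C(K)$. Write
$$
\langle\mu,a\rangle=\int_Ka(x)\,d\mu(x)\qquad\text{and}\qquad|a|_x=\sum_w|a_w|\,|w(x)|.
$$
Each $|\cdot|_x$ is a submultiplicative seminorm, and $|a(x)|\le|a|_x\le\|a\|$. Call $D\subseteq\mathcal A$ \emph{tight} if it is bounded and
$$
\forall\,x\in K,\qquad\lim_{m\to\infty}\sup_{a\in D}|a-P_ma|_x=0.
$$
Equivalently, $D$ is bounded, and totally bounded for each $|\cdot|_x$. So closures, finite unions, sums, differences and products of tight sets are tight. In a tight set, a coefficientwise convergent sequence converges boundedly and pointwise on $K$. By dominated convergence,
\begin{equation}\label{eq:cont}
a\mapsto\langle\mu,a\rangle\ \text{ is continuous on every tight set, for every }\mu\in M.
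\end{equation}
If $D$ is tight, then so is
$$
D^\sharp=\bigcup_{m=1}^\infty\Big\{\alpha ab:\ a,b\in D,\quad 0\le\alpha\le m,\quad\|P_ma\|\le\frac1m,\quad\alpha\|b\|\le1\Big\}.
$$
Indeed, $D^\sharp$ is bounded since $\|\alpha ab\|\le\|a\|$. The $m$th set in the union is tight, and its elements satisfy $|\alpha ab|_x\le|a|_x\le1/m+\sup_{a'\in D}|a'-P_ma'|_x$, which tends to $0$ as $m\to\infty$.

For $l\in\N$, let $\Gamma_l$ be the set of elements
\begin{equation}\label{eq:Gamma}
a=\sum_i\frac{y_i}{q_i}\xi_{i,q_i},\qquad\text{where $y\in B_{X^*}$ is finitely supported, $q_i\in\N$ and }\sum_i\frac{|y_i|}{q_i}\le6l.
\end{equation}
The terms with $i>N$ contribute at most $\sum_{i>N}|y_ix_i|\le\|\sum_{i>N}x_ie_i\|$ to $|a|_x$. Those with $i\le N$ and $q_i>N^2$ contribute at most $1/N$. Hence $\Gamma_l$ is tight. Define an increasing sequence of compact tight sets by $D_1=\overline{\Gamma_1}$ and
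$$
D_{l+1}=\overline{\Gamma_{l+1}\cup D_l\cup(D_l+D_l)\cup(D_l-D_l)\cup(D_l\cdot D_l)\cup D_l^\sharp}.
$$
Put $R_l=\sup_{a\in D_l}\|a\|\ge1$ and $p_l(\mu)=\max_{a\in D_l}|\langle\mu,a\rangle|$. Then
$$
\forall\,x,x'\in K,\qquad p_1(\delta_x-\delta_{x'})=\|x-x'\|.
$$
To see this, note that every $a$ in~\eqref{eq:Gamma} satisfies $|a(x)-a(x')|\le\sum_i|y_i||x_i-x_i'|\le\|x-x'\|$. Conversely, given $y$, the choice $q_i=\lfloor1/\max\{|x_i|,|x_i'|,2^{-i}\}\rfloor$ yields $a\in\Gamma_1$ with $a(x)-a(x')=y(x-x')$.

Set $\pi=p_1$, except when $X=\ell_2$ with its usual basis. In that case, for the sake of Theorem~\ref{thm:equiv}, set $\pi(\mu)=\|\beta\mu\|_2$, where $\beta\mu=\int_Kx\,d\mu(x)$. Either way, $\pi(\delta_x-\delta_{x'})=\|x-x'\|$, $\pi(\mu)\le\|\mu\|$, and
\begin{equation}\label{eq:pi}
\forall\,l\in\N,\qquad\pi(\mu)\le p_l(\mu)+\frac2l\|\mu\|.
\end{equation}
Only the case $X=\ell_2$ of~\eqref{eq:pi} needs proof. Given a finitely supported $y\in B_{\ell_2}$, take $q_i=\lceil1/(l|y_i|)\rceil$ on its support, so that $a\in\Gamma_l$. If $x\in K$ and $\tau(q_ix_i)\ne q_ix_i$, then $q_i\ge2$ and $|x_i|>1/q_i\ge l|y_i|/2$. Hence $|a(x)-y(x)|\le\sum_i2x_i^2/l\le2/l$, as required.

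Define a weak$^*$ lower semicontinuous seminorm on $M$ by
$$
\|\mu\|_V=\pi(\mu)+\sum_{l=1}^\infty\frac{p_l(\mu)}{2^lR_l}\le2\|\mu\|.
$$
Let $V$ be the Banach space obtained by factoring out its kernel and completing. We use the same symbol for a measure and its image in $V$. The space $V$ embeds isometrically into an $\ell_1$ sum of $\ell_2$ and the spaces $C(D_l)$, so it is separable. Moreover, \emph{$B_M$ is weakly compact in $V$.} Indeed, if a sequence in $B_M$ converges weak$^*$, then its image in each $C(D_l)$ converges boundedly and pointwise, hence weakly. Its image under $\beta$, when $X=\ell_2$, also converges weakly, and the tails of the above series are uniformly small on $B_M$.

The following lemma is the main step of the proof.

\begin{lemma}\label{lem:key}
For every $\e>0$ there is $\kappa(\e)>0$ such that for every $k\in\N$, every $\mu:\N^k\to B_M$ with steps at most $\kappa(\e)$ in $\|\cdot\|_V$ satisfies $\lim_\bn\|\mu(\bn)-\mu_0\|_V\le\e$. Here $\mu_0$ is the iterated weak$^*$ limit of $\mu$.
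\end{lemma}

\begin{proof}
Let $\mu$ have steps at most $\kappa$, and put $\nu=\mu-\mu_0$. Then $\|\nu\|\le2$, $\nu_0=0$ and $\|\nu_j-\nu_{j-1}\|_V\le\kappa$. By~\eqref{eq:pi}, $\|\nu\|_V\le2p_l(\nu)+4/l+2^{1-l}$ for every $l$. It thus suffices to show that for all $l\in\N$ and $\eta>0$,
\begin{equation}\label{eq:pl}
\lim_\bn p_l(\nu)\le2\eta+C(l,\eta)\kappa,
\end{equation}
where $C(l,\eta)$ does not depend on $k$ or $\mu$.

Choose $a=a(\bn)\in D_l$ with $|\langle\nu,a\rangle|=p_l(\nu)$, and put $b=a-a_0\in D_{l+1}$. Then $b_0=0$, and $\lim_\bn p_l(\nu)=|\lim_\bn\langle\nu,b\rangle|$ because $\nu_0=0$. On $[-R_{l+1},R_{l+1}]$ the function $t\mapsto t$ is within $\eta$ of a polynomial divisible by $t^2$, namely $t-t(1-t^2/R_{l+1}^2)^d$ for large $d$. So~\eqref{eq:pl} will follow once we show that for each integer $r\ge2$, with $N=l+2r$,
\begin{equation}\label{eq:power}
\Big|\lim_\bn\langle\nu,b^r\rangle\Big|\le2^{N+1}R_{N+1}R_{l+1}\kappa.
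\end{equation}

Fix $n_1,\ldots,n_{j-1}$ and let $n_j\to\mathscr U$. Then $\langle\nu_j-\nu_{j-1},b_{j-1}^r\rangle\to0$ by weak$^*$ convergence, and $\langle\nu_{j-1},b_j^r\rangle\to\langle\nu_{j-1},b_{j-1}^r\rangle$ by~\eqref{eq:cont}. Telescoping the numbers $\lim_\bn\langle\nu_j,b_j^r\rangle$ therefore gives
\begin{equation}\label{eq:telescope}
\lim_\bn\langle\nu,b^r\rangle=\sum_{j=1}^k\lim_\bn\big\langle\nu_j-\nu_{j-1},\,b_j^r-b_{j-1}^r\big\rangle.
\end{equation}
The norm of $\mathcal A$ is an $\ell_1$ norm, and $b_j\to b_{j-1}$ coefficientwise as $n_j\to\mathscr U$. Hence $\|b_j\|-\|b_j-b_{j-1}\|\to\|b_{j-1}\|$. Consequently the numbers $\rho_j=\lim_\bn\|b_j-b_{j-1}\|$ satisfy
\begin{equation}\label{eq:summable}
\sum_{j=1}^k\rho_j=\lim_\bn\|b\|\le R_{l+1}.
\end{equation}
Write $b_j^r-b_{j-1}^r=c_j(b_j-b_{j-1})$, where $c_j=\sum_{s=0}^{r-1}b_j^sb_{j-1}^{r-1-s}$. Both factors lie in $D_N$. Since $r\ge2$ and $b_0=0$, we have $\lim_\bn c_j=0$ coefficientwise. Fix $\rho>\rho_j$ and an integer $m\ge1/\rho$. For almost every $\bn$ we have $\|P_mc_j\|\le1/m$ and $\|b_j-b_{j-1}\|\le\rho$. For such $\bn$, the element $\rho^{-1}(b_j^r-b_{j-1}^r)$ lies in $D_N^\sharp\subseteq D_{N+1}$, and so
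$$
\big|\big\langle\nu_j-\nu_{j-1},\,b_j^r-b_{j-1}^r\big\rangle\big|\le\rho\,p_{N+1}(\nu_j-\nu_{j-1})\le\rho\,2^{N+1}R_{N+1}\kappa.
$$
Take $\lim_\bn$, let $\rho\downarrow\rho_j$, and use~\eqref{eq:telescope} and~\eqref{eq:summable} to obtain~\eqref{eq:power}.
\end{proof}

\subsection{The unbounded case}
Let $T^*$ be Tsirelson's original space; see~\cite{CS89}. It is reflexive, its unit vectors form a normalized $1$-unconditional basis, and $\|z_1+\dots+z_k\|\le2\max_j\|z_j\|$ for all successive blocks $z_1,\ldots,z_k$ supported in $(k,\infty)$. We need the following form of the concentration inequality of~\cite{BLS18}. If $h:\N^k\to T^*$ has steps at most $\kappa$, then, with the $h_j$ defined by weak limits,
\begin{equation}\label{eq:BLS}
\lim_\bn\|h(\bn)-h_0\|\le2\kappa.
\end{equation}
Indeed, $h_j-h_{j-1}$ has norm at most $\kappa$, depends only on $n_1,\ldots,n_j$, and tends to $0$ coordinatewise as $n_j\to\mathscr U$. So, given $\eta>0$, for almost every $\bn$ these $k$ vectors are within $\eta$ of successive blocks of norm at most $\kappa$ supported in $(k,\infty)$.

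For $r\in\N$, put $L_r=2^r+2/\kappa(4^{-r})$ and define a norm on $V$ by
$$
\|v\|_{(r)}=\inf_{\mu\in M}\big(2^{-r}\|\mu\|+L_r\|v-\mu\|_V\big).
$$
Then $2^{-r-1}\|v\|_V\le\|v\|_{(r)}\le L_r\|v\|_V$ for $v\in V$, and $\|\mu\|_{(r)}\le2^{-r}\|\mu\|$ for $\mu\in M$. Fix a bijection $i\mapsto(s(i),r(i))$ from $\N$ onto $\N^2$. For $v=(v_s)\in V^\N$, put
$$
\theta_i(v)=\pi(v_i)+\gamma_{s(i)}\|v_{s(i)}\|_{(r(i))},
$$
and define
$$
Y=\big\{v\in V^\N:\ (\theta_i(v))_i\in T^*\big\},\qquad\|v\|_Y=\|(\theta_i(v))_i\|_{T^*}.
$$
Then~\eqref{eq:sandwich} holds, so Lemma~\ref{lem:embed} with $\sigma(x)=\delta_x-\delta_0$ supplies $f$. Also, $\|v_s\|_V\le4\|v\|_Y/\gamma_s$. If $\|v\|_Y<1$, then for all $r,s\in\N$ there is $\mu\in B_M$ with
\begin{equation}\label{eq:approx}
\|\gamma_sv_s-2^r\mu\|_V\le1/L_r.
\end{equation}

We check that $Y$ is a separable reflexive Banach space. It is a subspace of the $T^*$ sum of the separable Banach spaces associated with the seminorms $\theta_i$, so it is separable. Consider a bounded sequence in $Y$. By~\eqref{eq:approx}, for each $s$ its $s$th coordinates lie arbitrarily close to weakly compact subsets of $V$, so by Grothendieck's criterion they form a relatively weakly compact set. Hence a subsequence converges weakly in each coordinate to some $v\in V^\N$. Each $\theta_i$ is a continuous seminorm in at most two coordinates, and the basis of $T^*$ is boundedly complete, so $v\in Y$. This basis is also shrinking, so the functionals that depend continuously on finitely many coordinates are dense in $Y^*$. The subsequence therefore converges weakly to $v$. Thus $Y$ is complete and reflexive.

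It remains to prove~\eqref{eq:goal}. Let $F=(F_s):X\to Y$ be uniformly continuous with $\sup\|F\|_Y<1$, and write $\omega=\omega_F$. The mapping $H:X\to T^*$ given by $H(x)=(\theta_i(F(x)))_i$ satisfies $\omega_H\le\omega$. Given $\e>0$, fix $m$ with $2\omega(3/\Lambda_m)\le\e$, and put $x=x_t(\bk,\bn)$ for $t=\Lambda_m^{-1}\mathbf 1_{\{1,\ldots,m\}}$. Thus $\Lim\|x\|=1$. For fixed $\bk$, the functions $\bn\mapsto F(x)$ and $\bn\mapsto H(x)$ have steps at most
$$
\eta(\bk)=\omega\big(2/\min_j\lambda_{k_j}\big),\qquad\text{and}\qquad\lim_\bk\eta(\bk)=0.
$$

We first control the tail of $H(x)$. Let $h(\bk)$ be the weak limit $\lim_\bn H(x)$. If $\bk$ and $\bk'$ differ in one entry, then $\lim_\bn\|x_t(\bk,\bn)-x_t(\bk',\bn)\|\le2/\Lambda_m$, where $\bn$ lists the variables that occur in either vector. Hence $h:\N^m\to T^*$ has steps at most $\omega(3/\Lambda_m)$. Applying~\eqref{eq:BLS} in $\bn$ and then in $\bk$ gives
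$$
\Lim\|H(x)-h_0\|\le\lim_\bk\big(2\eta(\bk)+\|h(\bk)-h_0\|\big)\le\e.
$$
Since the tails of $h_0$ tend to $0$, there is $i_0$ such that
\begin{equation}\label{eq:tail}
\Lim\big\|(\theta_i(F(x))\mathbf 1_{i>i_0})_i\big\|_{T^*}\le2\e.
\end{equation}

Next fix $r,s\in\N$. Use~\eqref{eq:approx} to choose $\mu(\bk,\bn)\in B_M$ with $\|\gamma_sF_s(x)-2^r\mu(\bk,\bn)\|_V\le1/L_r$. As a function of $\bn$, this has steps at most $2^{-r}(2/L_r+4\eta(\bk))$ in $\|\cdot\|_V$, which is at most $\kappa(4^{-r})$ for almost every $\bk$. Let $x'=x_t(\bk,\bn')$, with the same $\bk$ and new variables $\bn'$. By Lemma~\ref{lem:key},
$$
\lim_\bk\lim_\bn\lim_{\bn'}\gamma_s\|F_s(x)-F_s(x')\|_V\le2\cdot2^r4^{-r}+\frac2{L_r}\le\frac4{2^r}.
$$
As $r$ is arbitrary, this limit is $0$ for every $s$. So $\theta_i(F(x)-F(x'))$ has limit $0$ for every $i$. Using this for $i\le i_0$, and~\eqref{eq:tail} for $i>i_0$, we conclude that
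$$
\lim_\bk\lim_\bn\lim_{\bn'}\|F(x)-F(x')\|_Y\le4\e.
$$
In the same limit $\|x\|$ and $\|x'\|$ tend to $1$. For almost every $(\bn,\bn')$ the vectors $x$ and $x'$ are disjointly supported, so $\|x-x'\|\ge\|x\|$. This proves~\eqref{eq:goal} with $c=1/2$, and with it Theorem~\ref{thm:main}.\qed

\begin{remark}
The argument of Section~\ref{sec:bounded} shows that $c_0$ does not embed uniformly into any countable $\ell_1$ sum of spaces isomorphic to $\ell_1$. By Kalton's annular decomposition~\cite{Kal04}, the Lipschitz-free space over the integer grid of $c_0$ embeds linearly into such a sum; Sar\i~\cite{Sar26} recently proved that this free space is isomorphic to a separable dual. It contains every separable metric space coarsely, and we now see that it does not contain $c_0$ uniformly. For $X=c_0$ the space $Y$ of Theorem~\ref{thm:main} cannot be reflexive, by~\cite{Kal07}.
\end{remark}

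\section{Proof of Theorem~\ref{thm:equiv}}

We use Ribe's device~\cite{Rib84} of absorbing a summand along a slowly varying path of isomorphisms. Let $Y$ be the reflexive space constructed above for $X=\ell_2$. The map $\beta$ extends to $V$, with $\pi(v)=\|\beta v\|_2$. Let $E$ be the $T^*$ sum of copies of $\ell_2$. Then $\|v\|_Y$ is within a factor $2$ of $\|(\beta v_s)_s\|_E+[v]$, where
$$
[v]=\big\|\big(\gamma_{s(i)}\|v_{s(i)}\|_{(r(i))}\big)_i\big\|_{T^*}.
$$
If all the $v_s$ are measures, then $[v]\le\sum_s\gamma_s\|v_s\|$.

Write elements of $\ell_2\oplus E$ as $\bx=(x_0,x_1,\ldots)$. For $n\in\N$, define $U_n:\ell_2\oplus E\to E$ by
$$
U_n\bx=(x_1,\ldots,x_{n-1},x_0,-x_n,-x_{n+1},\ldots).
$$
For $0\le\alpha\le1$, let $U_{n+\alpha}$ be $U_n$ followed by the rotation through the angle $90\alpha$ degrees in the coordinates $n$ and $n+1$. This is consistent, since at $\alpha=1$ the rotation sends $(x_0,-x_n)$ to $(x_n,x_0)$. The left and right shifts are bounded on $T^*$~\cite[Chapter~I]{CS89}. Hence there is $C_0$ such that
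$$
\forall\,t,t'\ge1,\qquad\|U_t\|,\|U_t^{-1}\|\le C_0\qquad\text{and}\qquad\|U_t-U_{t'}\|\le C_0|t-t'|.
$$

Put $t(\rho)=1+(2C_0^2)^{-1}\log\max\{\rho,1\}$ and $G(\bx)=U_{t(\|\bx\|)}\bx$. If $\|\bx'\|\le\|\bx\|$, then
$$
\big\|G(\bx)-G(\bx')-U_{t(\|\bx\|)}(\bx-\bx')\big\|\le C_0\big(t(\|\bx\|)-t(\|\bx'\|)\big)\|\bx'\|\le\frac{\|\bx-\bx'\|}{2C_0},
$$
so $G$ is bi-Lipschitz. It is onto $E$, because for each $\mathbf y\in E$ the bounded continuous function $\rho\mapsto\|U_{t(\rho)}^{-1}\mathbf y\|$ has a fixed point in $[0,\infty)$.

Define $S:\ell_2\to M$ by $S(x)=\|x\|\delta_{x/\|x\|}$ and $S(0)=0$, so that $\beta S(x)=x$. Given $(x_0,v)\in\ell_2\oplus Y$, put $x_s=\beta v_s$ for $s\ge1$ and $\mathbf y=G(\bx)$, and set
$$
\Psi(x_0,v)_s=v_s-S(x_s)+S(y_s).
$$
Then $\beta\Psi(x_0,v)_s=y_s$. With $t=t(\|\bx\|)$, we have $y_s=x_s$ for $1\le s<\lfloor t\rfloor$, and $\|\bx\|\le e^{2C_0^2t}$. Therefore
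$$
[\Psi(x_0,v)-v]\le(1+C_0)e^{2C_0^2t}\sum_{s\ge\lfloor t\rfloor}2^{-s^2},
$$
which is bounded independently of $(x_0,v)$. Since $G$ is bi-Lipschitz, it follows that $\Psi$ maps into $Y$ and satisfies the required inequalities. Finally, $\Psi$ is bijective. The unique preimage of $w\in Y$ is given by $\mathbf y=(\beta w_s)_s$, $\bx=G^{-1}(\mathbf y)$ and $v_s=w_s-S(y_s)+S(x_s)$.\qed

\section{Proof of Theorem~\ref{thm:all}}

This proof is independent of the previous ones. From a uniformly continuous approximation we extract a slowly varying partition of unity on a discrete cube. That such partitions cannot exist is a form of Nowak's observation~\cite{Now07} that cubes fail property~A. The use of a free space as the target goes back to~\cite{JLS86}.

For $j,n\in\N$, let $S_{j,n}=\{-4^j,\ldots,4^j\}^{3^n}$ with the $\ell_\infty$ metric. Let $\mathcal F_{j,n}$ be the space of signed measures on $S_{j,n}$ of total mass zero, normed by duality with the $1$-Lipschitz functions. Since $\frac12\mathrm{sign}(\mu)$ is $1$-Lipschitz, $\sum_s|\mu(s)|\le2\|\mu\|$ for $\mu\in\mathcal F_{j,n}$. The space $Y=(\bigoplus_{j,n}\mathcal F_{j,n})_2$ is separable and reflexive.

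Let $X$ be infinite dimensional. By Dvoretzky's theorem, for each $n$ there is a linear operator $J_n:\ell_2^n\to X$ with $\frac12\|t\|_2\le\|J_nt\|\le\|t\|_2$. By the Hahn--Banach theorem there is a linear contraction $T_n:X\to\ell_\infty^{3^n}$ that preserves the norm of $J_nt$ for every $t\in\{-1,0,1\}^n$. By Riesz's lemma there are $z_{j,n}\in X$ with $\|z_{j,n}\|=8\cdot4^j$ and $\|z_{j,n}-z_{j,n'}\|\ge4\cdot4^j$ for $n\ne n'$. The open balls with centers $z_{j,n}$ and radii $2\cdot4^j$ are then pairwise disjoint.

Let $\chi(t)=\min\{1,(2-t)_+\}$, and let $[y]$ denote the coordinatewise rounding of $y$ to a nearest integer. Define $g:X\to Y$ by
$$
g(x)_{j,n}=\delta_{[h_{j,n}(x)]}-\delta_0,\qquad\text{where}\qquad h_{j,n}(x)=\chi\big(4^{-j}\|x-z_{j,n}\|\big)\,T_n(x-z_{j,n}).
$$
Each $h_{j,n}$ is $3$-Lipschitz and bounded by $4^j$, and at most one of them is nonzero at any point. Hence $\|g(x)-g(x')\|\le6\|x-x'\|+2$, and $f=g|_{\mathscr N}$ is $8$-Lipschitz.

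Let $F:X\to Y$ be uniformly continuous. Fix $j\ge2$ and put $\rho=4^j$. We claim that
\begin{equation}\label{eq:far}
\sup_{x\in9\rho B_X}\|F(x)-g(x)\|>\frac\rho{16}.
\end{equation}
This implies~\eqref{eq:linear}, because moving $x$ to a point of $\mathscr N$ within distance $1$ changes $\|F(x)-g(x)\|$ by at most $\omega_F(1)+8$.

Suppose that~\eqref{eq:far} fails, and fix $n$. For $\e\in\{-1,1\}^n$, put $x_\e=z_{j,n}+\rho n^{-1/2}J_n\e\in9\rho B_X$ and $y_\e=h_{j,n}(x_\e)=T_n(x_\e-z_{j,n})$. Then $\|y_\e\|_\infty\ge\rho/2$. If $\e$ and $\e'$ differ in $d$ entries, then
\begin{equation}\label{eq:cube}
\rho\sqrt{d/n}\le\|y_\e-y_{\e'}\|_\infty=\|x_\e-x_{\e'}\|\le2\rho\sqrt{d/n}.
\end{equation}
Let $\mu_\e=F(x_\e)_{j,n}$. It is within $\rho/16$ of $\delta_{[y_\e]}-\delta_0$, so $\sum_s|\mu_\e(s)|\le2+\rho/8$. For $s\in S_{j,n}$, define
$$
\psi_\e(s)=\Big(1-\frac4\rho\|s-y_\e\|_\infty\Big)_+\qquad\text{and}\qquad w_s(\e)=\psi_\e(s)|\mu_\e(s)|.
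$$
The function $\psi_\e$ is $(4/\rho)$-Lipschitz, $\psi_\e(0)=0$ and $\psi_\e([y_\e])\ge3/4$. Therefore
\begin{equation}\label{eq:mass}
\sum_sw_s(\e)\ge\sum_s\psi_\e(s)\mu_\e(s)\ge\frac34-\frac14=\frac12.
\end{equation}
For every edge $\{\e,\e'\}$ of the cube, \eqref{eq:cube} gives
\begin{equation}\label{eq:edge}
\sum_s|w_s(\e)-w_s(\e')|\le2\omega_F\Big(\frac{2\rho}{\sqrt n}\Big)+\Big(2+\frac\rho8\Big)\frac8{\sqrt n}.
\end{equation}

On the other hand, by~\eqref{eq:cube} any two points in the support of $w_s$ differ in fewer than $n/4$ entries. If this support is nonempty, fix a point in it, and charge each edge inside the support to its endpoint farther from that point. Each vertex is charged at most $n/4$ times, so
$$
\sum_{\text{edges}}|w_s(\e)-w_s(\e')|=n\sum_\e w_s(\e)-2\sum_{\text{edges}}\min\{w_s(\e),w_s(\e')\}\ge\frac n2\sum_\e w_s(\e).
$$
Sum over $s$ and use~\eqref{eq:mass}. Since there are $n2^{n-1}$ edges, the left side of~\eqref{eq:edge} is at least $1/2$ for some edge. The right side tends to $0$ as $n\to\infty$, a contradiction.\qed

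\end{document}
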